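# Resonant tori of dimension two and three survive arbitrary analytic perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gentile proved that a non-degenerate critical point of the averaged perturbation gives rise to lower-dimensional invariant tori. For tori of dimension two and three we remove every non-degeneracy assumption on the perturbation. At a resonance of any multiplicity $s$, at least $s+1$ tori survive for all values of the perturbation parameter outside a very thin set. This holds for every Bryuno frequency in dimension two and almost every frequency in dimension three. In arbitrary dimension we weaken non-degeneracy to finite multiplicity. The main new tool is a quasi-analyticity theorem in the perturbation parameter.

## 1. Results

Let $d=r+s$ with $r\ge2$, $s\ge1$. Consider a real-analytic Hamiltonian
$$H=H_0(I)+\varepsilon f(I,\varphi),\qquad \varphi=(\alpha,\beta)\in\mathbb T^r\times\mathbb T^s .$$
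Let $\mathcal A\subset\mathbb R^r$ be open, and let $\omega\mapsto I_\omega$ be analytic on $\mathcal A$, with
$$\nabla H_0(I_\omega)=(\omega,0),\qquad \det H_0''(I_\omega)\ne0 .$$
*Gentile's model* [G] is the case $H_0=|I|^2/2$, $f=f(\varphi)$.

Write $\langle\cdot\rangle$ for the average over $\mathbb T^r$ and $|\nu|$ for the $\ell^1$ norm. Put
$$f_0(\beta;\omega)=\langle f(I_\omega,\cdot,\beta)\rangle,\qquad D=\omega\cdot\partial_\psi,\qquad a_k(\omega)=\min_{\nu\in\mathbb Z^r,\ 0<|\nu|\le2^k}|\omega\cdot\nu| .$$
The vector $\omega$ is *Bryuno* if $\sum2^{-k}\log(1/a_k)<\infty$. We write $O(x^\infty)$ for "$O(|x|^L)$ for every $L$".

An *$\omega$-torus* is a real-analytic solution of $D\Gamma=X_H(\Gamma)$ of the form
$$\Gamma(\psi)=(\psi,\beta,J)+z(\psi),\qquad \psi\in\mathbb T^r,\quad\langle z\rangle=0. \tag{1}$$
We call $\beta\in\mathbb T^s$ its *phase*. For non-resonant $\omega$, two $\omega$-tori that meet differ by a translation of $\psi$. So tori with distinct phases are disjoint.

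An isolated critical point of $f_0$ is *essential* if each of its neighbourhoods contains a critical point of every function sufficiently $C^2$-close to $f_0$. Examples are non-degenerate points, points of non-zero index, and local extrema. A critical point has *finite multiplicity* if the local algebra $\mathbb R\{\beta\}/(\partial_\beta f_0)$ is finite-dimensional.

### Previous results

Gentile [G] proves two theorems at a non-degenerate critical point of $f_0$. His Theorem 1 gives a torus for each small $\varepsilon$ and most $\omega$. His Theorem 2 fixes a Bryuno $\omega$, assumes also that the Hessian eigenvalues are distinct, and gives a torus for a set of $\varepsilon$ of density one at $0$. Other results under non-degeneracy are in [T, CW, CKLY, LY]. The papers [GGG, QLY, DJL] treat degenerate cases under higher-order non-degeneracy conditions.

A long-standing conjecture (see [CKLY, CG]) says that, for convex $H_0$ and most $\omega$, at least $s+1$ tori survive *any* perturbation. It is known for $r=1$ (Bernstein–Katok [BK]) and for $s=1$ (Cheng [C1, C2]).

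For $r,s\ge2$, the results without non-degeneracy that I know of give one torus, for all small $\varepsilon$, in special non-convex settings. Corsi–Gentile [CG] treat time-reversible forced rotators. Trujillo [Tr] treats $H_0$ with an indefinite Hessian of a particular type. Neither covers Gentile's model, even for $r=s=2$.

### New results

**Theorem A.** *Let $s$ and $f$ be arbitrary. Suppose that either*

- *$r=2$ and $\omega\in\mathcal A$ is any Bryuno vector, or*
- *$r=3$ and $\omega\in\mathcal A$ lies outside a null set depending on $H_0$ and $f$.*

*Then there is a set $\mathcal E\subset\mathbb R$ with $\operatorname{meas}((-\varrho,\varrho)\setminus\mathcal E)=O(\varrho^\infty)$ such that, for $\varepsilon\in\mathcal E$, $H$ has at least $s+1$ disjoint $\omega$-tori. Their phases have asymptotic Puiseux expansions as $\varepsilon\to0^\pm$. Moreover, every essential critical point of $f_0$ is the limit of the phases of such a family of tori.*

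**Corollary B.** *In Gentile's model let $r\in\{2,3\}$, let $s$ and $f$ be arbitrary, and let $\mathcal A$ be bounded. The measure of the set of $\omega\in\mathcal A$ without $s+1$ disjoint $\omega$-tori tends to $0$ as $\varepsilon\to0$.*

**Theorem C.** *Let $r\ge2$ be arbitrary. Let $\mathcal D\subset\mathcal A$ be a compact set on which $|\omega\cdot\nu|\ge\gamma|\nu|^{-r}$ for all $\nu\neq0$, with $\gamma>0$. Suppose that for $\omega\in\mathcal D$ all critical points of $f_0(\cdot;\omega)$ have finite multiplicity. Then, for every small $\varepsilon$, there are $s+1$ disjoint $\omega$-tori for all $\omega\in\mathcal D$ outside a set of measure $O(\varepsilon^\infty)$.*

*Locally, a single essential critical point $\beta_0$ of $f_0(\cdot;\omega_0)$ of finite multiplicity gives a torus with phase near $\beta_0$, for all $\omega\in\mathcal D$ near $\omega_0$ outside such a set.*

The tori in Theorems A and C are reducible. They satisfy $J=I_\omega+O(\varepsilon)$, and $z=O(\varepsilon)$ on a fixed complex strip.

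Corollary B proves the conjecture for Gentile's model with $r=2,3$. Together with [BK, C2], this covers all resonances of that model with $d\le5$. Theorem A proves it for general $H_0$ and $r=2,3$, up to the excluded values of $\varepsilon$. Theorem C strengthens Gentile's Theorem 1 on lower-dimensional tori for every $r$. I do not prove the conjecture for arbitrary $f$ when $r\ge4$. The constants depend on $f$ itself, not only on its norm.

### Method

We reduce the problem to finitely many equations (§§2–3) and find $s+1$ formal solutions (§4). These may be degenerate to all orders. We therefore solve a non-degenerate auxiliary system instead, which leaves a residual $O(\varepsilon^\infty)$ in the original equations (§6). The quasi-analyticity theorem of §5 shows that this residual is exactly zero for most $\varepsilon$.

The counterterms are Moser's [M], and the order-doubling scheme is Bryuno's. The principle that formal degeneracy can force exact degeneracy goes back to Rüssmann [R]; see also [EFK]. Lemma 6 is a desingularisation argument of the kind used by Wilkie [W]. Section 5 uses Moser's logarithmic test function and the Carleman–Bers–Vekua similarity principle. For quasi-analyticity in the frequency variable, see [MS].

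## 2. A theorem with counterterms

Fix $\omega_0\in\mathcal A$. Let $N_\omega$ be the Jacobian matrix of $X_{H_0}$ at $I_\omega$; it is nilpotent. Fix a non-increasing sequence $\rho_k\in(0,1/2]$, $k\geq1$, with
$$\sum_k2^{-k}\log(1/\rho_k)<\infty .$$

All parameters are now complex. The triple $(\varepsilon,\beta,J)$ lies near $\{0\}\times\mathbb T^s\times\{I_{\omega_0}\}$, and $(\omega,N)$ lies in a fixed ball about $(\omega_0,N_{\omega_0})$. Put
$$G(\psi,z)=X_H((\psi,\beta,J)+z)-(\omega,0,0).$$
The unknown $U=(z,P,b,B)$ consists of a vector function, a matrix function, a constant vector and a constant matrix. Its *errors* are
$$e=Dz-G(z)-b-Bz,\qquad E=DP+PN-(G_z(z)+B)P .$$
If the parameters are real, $P$ is invertible, and $e,E,b,B$ vanish, then (1) is a reducible $\omega$-torus.

Let $\Sigma(N)$ consist of the eigenvalues of $N$ and their differences, including $0$. Define
$$\delta_k=\operatorname{dist}\big(\{i\omega\cdot\nu:0<|\nu|\le2^k\},\Sigma(N)\big),$$
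$$\mathcal G_n(c)=\Big\{(\omega,N):\sum_{k\le n}2^{-k}\log^+\frac{\rho_k}{\delta_k}\le c\Big\},\qquad \mathcal G=\bigcap_n\mathcal G_n(0).$$
Taking $c>0$ admits exponentially small divisors. This will be crucial in §5.

**Proposition 1.** *There are $\kappa>0$, depending only on the analyticity strip of $f$, and $c_0,\varepsilon_0>0$ with the following property. For $0\le c\le c_0$ there is a function $U^c$ of the parameters, defined for $|\varepsilon|<\varepsilon_0$, with values in the bounded holomorphic functions on $|\operatorname{Im}\psi|<\kappa$, such that:*

*(a) $U^c$ is holomorphic in $(\varepsilon,\beta,J)$, commutes with complex conjugation, and has $\langle z\rangle=0$. At $\varepsilon=0$ it equals $(0,\mathrm{Id},-G(0),N-G_z(0))$.*

*(b) $U^0$ is $C^\infty$. Its errors and $\bar\partial U^0$ vanish to infinite order where $(\omega,N)\in\mathcal G$.*

*(c) Given $k$, for small $c>0$ the function $U^c$ is $C^k$. The derivatives of $U^c-U^0$ of order $\le k$ are $O(\operatorname{dist}((\omega,N),\mathcal G)^\infty)$. The derivatives of $\bar\partial U^c$ of order $<k$ are $O(e^{-\kappa2^n})$ on $\mathcal G_n(c)$, uniformly in $n$.*

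**Proof.** *Step 1: the scheme.* Consider the Banach algebra of series
$$u=\sum_{j\ge0}\sum_{|\nu|\le j}u_{j\nu}\tau^je^{i\nu\cdot\psi},\qquad \|u\|_R=\sum|u_{j\nu}|R^j .$$
If $u$ has order $\ge j$ in $\tau$, then $\|u\|_{R'}\le(R'/R)^j\|u\|_R$ for $R'\le R$.

Multiply the Fourier coefficient $G_\nu(z)$ of $G$ by $\tau^{|\nu|}$. For $R\le R_0=e^{6\kappa}$, with $\kappa$ small, $G$ becomes a uniformly bounded holomorphic map on a fixed ball of vectors over this algebra, and $G-G_0=O(\varepsilon)$.

Start with $U_0=(0,\mathrm{Id},-G_0(0),N-G_0'(0))$. Its errors are $O(\varepsilon)$ and have order $\ge1$. Suppose that $U_{n-1}=(z,P,b,B)$ has degree $<2^{n-1}$ in $\tau$ and errors of order $\ge2^{n-1}$. Put $Q=P^{-1}$. Discarding terms of order $\ge2^n$, define $\Delta_n=U_n-U_{n-1}=(Pv,PW,b',B')$ by
$$\begin{aligned}(D-N)v&=Q(b'+B'z-e),&\langle Pv\rangle&=0,\\ (D-\operatorname{ad}_N)W&=Q(B'P+G_{zz}(z)[Pv]P-E),&\langle W\rangle&=0.\end{aligned}$$

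Let $\mathcal L$ invert $D-N$ on the modes $0<|\nu|\le2^n$ and annihilate constants. Then $v=v_0+\mathcal L(Q(b'+B'z-e))$. The condition $\langle Pv\rangle=0$ and the averages of the two equations form a square linear system for $(v_0,b',B')$ over $\mathbb C[\tau]/(\tau^{2^n})$. At $\tau=0$ its matrix is
$$(v_0,b',B')\mapsto(v_0,\ b'+Nv_0,\ B'+G_0''(0)[v_0]), \tag{2}$$
which has a bounded inverse.

So $\Delta_n$ is uniquely defined, has order $\ge2^{n-1}$, and is holomorphic in all parameters where $\delta_n>0$. The new errors consist of $Ev$, $EW$, terms at least quadratic in $\Delta_n$, and discarded terms. They have order $\ge2^n$.

*Step 2: estimates.* Assume
$$\sum_{k\le n}2^{-k}\log^+\frac{\rho_k}{2\delta_k}\le c_0. \tag{3}$$
Put $M_k=C2^k\max(1,\delta_k^{-4d^2})$ with $C$ large. By Cramer's rule, the inverses of $D-N$ and $D-\operatorname{ad}_N$ on the modes $0<|\nu|\le2^k$ have norm $O(2^{-k}M_k/C)$. Set
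$$R_k=R_0\quad(k\le k_0),\qquad R_k=R_{k-1}M_k^{-6/2^k}\quad(k>k_0).$$
If $c_0$ is small and $k_0$ is large, (3) gives $R_n\ge e^{5\kappa}$. It also bounds $M_k$ for $k\le k_0$.

We claim that, for $k\le n$, $\Delta_k$ and the errors of $U_k$ have $R_k$-norm $O(2^{-k}\varepsilon)$. Assume this for smaller indices. At step $k$, let $u$ be $(Q-\mathrm{Id})b'$ or $QB'z$, with $b',B'$ of norm one and independent of $\tau$. Consider the part of $u$ with orders in $[2^{j-1},2^j)$.

- If $j<k$, it depends only on $U_j$, so it is $O(\varepsilon)$ at radius $R_j$. Passing to $R_{j+1}$ gains a factor $M_{j+1}^{-3/2}$ when $j\ge k_0$.
- If $j=k$, it is $O(\varepsilon)$ at radius $R_{k-1}$. Passing to $R_k$ gains $M_k^{-3}$ when $k>k_0$.

In all cases its image under $\mathcal L$ has $R_k$-norm $O(2^{-j}\varepsilon)$. Hence $\|\mathcal Lu\|_{R_k}=O(\varepsilon)$, and the matrix of the linear system differs from (2) by $O(\varepsilon)$.

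For small $\varepsilon_0$, therefore, $\Delta_k$ and the new errors are at most $M_k^2$ times the old errors in $R_k$-norm. For $k>k_0$, passing from $R_{k-1}$ to $R_k$ multiplies the old errors by at most $M_k^{-3}$. This proves the claim.

Now set $\tau=1$. Under (3), $\Delta_n$ and the errors of $U_n$ are $O(\varepsilon e^{-2\kappa2^n})$ on $|\operatorname{Im}\psi|<\kappa$.

*Step 3: gluing.* On $\mathcal G_n(c)$ we have $\delta_k\ge\rho_ne^{-c2^n}$ for $k\le n$. Put $r_n(c)=(\theta2^{-n}\rho_ne^{-c2^n})^{2d}$ with $\theta$ small. Eigenvalues are Hölder continuous with exponent $1/(2d)$. So moving a point of $\mathcal G_n(c)$ by at most $3r_n$ changes each $\delta_k$, $k\le n$, by a relative amount at most $2^{-n}$. In particular (3) holds at the new point.

By mollification, choose conjugation-invariant cutoffs $\chi_n(\omega,N)$ equal to $1$ within $r_n$ of $\mathcal G_n(c)$, supported within $2r_n$ of it, and with $k$-th derivatives $O(r_n^{-k})$. Set
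$$U^c=U_0+\sum_{n\ge1}\chi_n\Delta_n .$$
Since $\log(1/\rho_n)=o(2^n)$, Cauchy estimates give $\|\chi_n\Delta_n\|_{C^k}=O(e^{-\kappa2^n})$ whenever $2dkc<\kappa$. Thus, within $r_n$ of $\mathcal G_n(c)$, the function $U^c$ differs from the holomorphic function $U_n$ by $O(e^{-\kappa2^n})$ in $C^k$.

For $c>0$ and large $n$, the $r_n(0)$-neighbourhood of $\mathcal G$ lies in $\mathcal G_n(c)$. Also $e^{-\kappa2^n}=O(r_{n+1}(0)^\infty)$. These facts give (b) and (c), and (a) holds by construction. ∎

## 3. The reduced potential and Theorem C

Take real parameters, with $\omega$ near $\omega_0$, and use $U^0$. By (a) and the implicit function theorem, the equation $B=0$ determines $N$ as a smooth function of $(\varepsilon,\beta,J,\omega)$. With $\Gamma$ as in (1), put
$$S=\langle\Gamma_I\cdot D\Gamma_\varphi-H(\Gamma)\rangle=J\cdot(\omega,0)-H_0(J)-\varepsilon\langle f(J,\cdot,\beta)\rangle+O(\varepsilon^2).$$
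Solve $\partial_JS=0$ for $J$, and call the resulting value $V(\varepsilon,\beta,\omega)$. Then
$$J=I_\omega+O(\varepsilon),\qquad N=N_\omega+O(\varepsilon),\qquad V=V_0(\omega)-\varepsilon V_1,$$
where $V_1$ is smooth and $V_1|_{\varepsilon=0}=f_0$.

All derivatives of $U^0$ are analytic in $\beta$, and at $\varepsilon=0$ neither $J$ nor $N$ depends on $\beta$. By implicit differentiation, the Taylor coefficients of $V$ in $\varepsilon$ are analytic in $\beta$.

We have $D\Gamma-X_H(\Gamma)=b+e$, so the first variation of the action is
$$\delta S=\langle\delta\Gamma_I\cdot(b+e)_\varphi-\delta\Gamma_\varphi\cdot(b+e)_I\rangle .$$
Apply this to the derivatives of $\Gamma$ with respect to $\psi$, $\beta$ and $J$. Their averages form the standard basis of $\mathbb R^{2d}$, and translating $\psi$ leaves $S$ unchanged. Hence
$$|b|\le C(|\partial_\beta V|+\sup|e|). \tag{4}$$
In particular, *a critical point of $V(\varepsilon,\cdot,\omega)$ at which $(\omega,N)\in\mathcal G$ is the phase of an $\omega$-torus.*

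**Proof of Theorem C.** Take $\rho_k=\gamma'e^{-k^2}$, with $\gamma'$ so small that $2\rho_k\le\min(1,\gamma2^{-rk})$. By compactness we may work near one $\omega_0$.

By Lusternik–Schnirelmann theory, $V_1(\varepsilon,\cdot,\omega)$ has at least $s+1$ critical points. They lie near critical points of $f_0(\cdot;\omega_0)$, and there is one near each essential point. Let $\beta_0$ have finite multiplicity. It suffices to bound the measure of those $\omega\in\mathcal D$ for which some critical point near $\beta_0$ has $(\omega,N)\notin\mathcal G$.

The function
$$\Pi(x,\varepsilon,\beta,\omega)=|\det(ix-N)\det(ix-\operatorname{ad}_N)|^2,\qquad x\in\mathbb R,$$
is smooth, and is a power of $x$ at $\varepsilon=0$. Consider the ring of smooth germs at $(0,0,\beta_0,\omega_0)$ modulo the ideal $(\partial_\beta V_1,\Pi)$. Its quotient by $(\varepsilon,\omega-\omega_0)$ is finite-dimensional. By the Malgrange preparation theorem, it is a finitely generated module over the germs in $(\varepsilon,\omega)$.

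By Cayley–Hamilton, the ideal contains a monic polynomial $R(x;\varepsilon,\omega)$ of some degree $\mu\ge1$, with smooth coefficients independent of $\beta$. Thus $|R|\le C\Pi$ at the critical points in question, for small $x$.

Suppose $\delta_k<\rho_k$ at such a point. Since $\Sigma(N)=O(|\varepsilon|^{1/(2d)})$, some $0<|\nu|\le2^k$ satisfies
$$|\omega\cdot\nu|\le C|\varepsilon|^{1/(2d)},\qquad |R(\omega\cdot\nu;\varepsilon,\omega)|\le C\rho_k .$$
The first inequality forces $2^k\ge|\nu|\ge|\varepsilon|^{-a}$ for a fixed $a>0$.

On the slab $|\omega\cdot\nu|\le1$, the $\mu$-th derivative of $R(\omega\cdot\nu;\varepsilon,\omega)$ in the unit direction of $\nu$ is $\mu!\|\nu\|_2^\mu+O(|\nu|^{\mu-1})\ge1$. A function with $|h^{(\mu)}|\ge1$ on an interval has $\operatorname{meas}\{|h|\le\rho\}\le C_\mu\rho^{1/\mu}$. So the excluded measure is at most
$$C\sum_{2^k\ge|\varepsilon|^{-a}}2^{rk}e^{-k^2/\mu}=O(\varepsilon^\infty).\qquad∎$$

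## 4. Formal critical points

We treat $\varepsilon>0$; the other sign is identical. Let $\mathcal O_n=\mathbb R\{x_1,\dots,x_n\}[[\varepsilon]]$. This ring is Noetherian. Weierstrass division and preparation in an $x$-variable hold in it, by applying the analytic theorems order by order in $\varepsilon$.

Let $h^{[L]}$ be the truncation of $h$ modulo $\varepsilon^L$. Given a real sequence $(x^j,\varepsilon_j)\to0$ with $\varepsilon_j>0$, call $h$ *negligible* if $h^{[L]}(x^j,\varepsilon_j)=O(\varepsilon_j^L)$ for every $L$.

**Lemma 2.** *Let $\mathfrak p\subset\mathcal O_n$ be prime, with $\varepsilon\notin\mathfrak p$. There are $g_1,\dots,g_k\in\mathfrak p$ and $h\notin\mathfrak p$ such that $h\mathfrak p\subset(g_1,\dots,g_k)$ and some $k\times k$ minor of $\partial_xg$ is not in $\mathfrak p$.*

**Proof.** We use induction on $n$. If $\mathfrak p=0$, which is forced when $n=0$, take $k=0$.

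Otherwise divide a non-zero element of $\mathfrak p$ by the largest possible power of $\varepsilon$. After a linear change of $x$, preparation gives a Weierstrass polynomial in $x_n$ lying in $\mathfrak p$. By division, $\mathfrak p$ is generated by finitely many elements of $\mathcal O_{n-1}[x_n]$. Apply the induction hypothesis to $\mathfrak p'=\mathfrak p\cap\mathcal O_{n-1}$, obtaining $g_1,\dots,g_{k-1}$ and $h'$.

Choose $g_k\in\mathfrak p\cap\mathcal O_{n-1}[x_n]$ of least degree among those with leading coefficient $a\notin\mathfrak p'$. By minimality, $\partial_{x_n}g_k\notin\mathfrak p$, and every polynomial of lower degree in $\mathfrak p$ has all its coefficients in $\mathfrak p'$. Pseudo-division of the generators by $g_k$ shows that $h=h'a^j$ works for large $j$. The required minor is block triangular. ∎

**Lemma 3.** *Suppose that $F_1,\dots,F_l$ are negligible, and that $h_0$ is negligible along no subsequence. Then there is a real formal Puiseux series $\hat x(\varepsilon)$, with $\hat x(0)=0$, on which all $F_i$ vanish and $h_0$ does not.*

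**Proof.** The negligible elements form an ideal, which can only grow on passing to subsequences. By Noetherianity, pass to a subsequence for which this ideal $\mathfrak p$ can grow no further.

If $h\notin\mathfrak p$, there is $M$ such that $|h^{[M+1]}(x^j,\varepsilon_j)|\ge\varepsilon_j^M$ for all large $j$. Otherwise a diagonal subsequence would make $h$ negligible. Hence $\mathfrak p$ is prime, and $\varepsilon,h_0\notin\mathfrak p$.

Take $g$, $h$ and a minor $\delta$ from Lemma 2. Let $M$ correspond to $h_1=h\delta h_0$, and let $L>2M$. The semianalytic set
$$\{\varepsilon>0,\quad|g^{[L+1]}|<\varepsilon^L,\quad|h_1^{[M+1]}|\ge\varepsilon^M\}$$
accumulates at the origin. By the curve selection lemma it contains a convergent Puiseux arc tending to the origin.

On this arc $g=O(\varepsilon^L)$, while $h_1$ and $\delta$ have order at most $M$. Hensel's lemma corrects the arc by $O(\varepsilon^{L-M})$ to a formal zero of $g$. There $h_1$ is still non-zero, so all of $\mathfrak p$ vanishes and $h_0$ does not. ∎

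Fix $\omega$. A *formal critical point* is a real Puiseux series $\hat\beta(\varepsilon)$, with $\hat\beta(0)\in\mathbb T^s$, that annihilates the Taylor series of $\partial_\beta V$.

**Proposition 4.** *There are at least $s+1$ formal critical points. Every essential critical point of $f_0$ is the constant term of one.*

**Proof.** The second statement follows by applying Lemma 3 to true critical points of $V$ converging to the given point.

For the first, let $Z$ be the set of constant terms of formal critical points. We may assume that $Z$ is finite. Choose $\varrho$ so that the $3\varrho$-balls about its points are embedded and disjoint. There is $M$ such that $|\partial_\beta V|\ge\varepsilon^M$ outside the open $\varrho$-balls, for all small $\varepsilon$. Otherwise Lemma 3 would produce another point of $Z$.

The unit-speed downward gradient flow, run for time $\varrho$, moves $\{V\le t\}$ minus the open $2\varrho$-balls into $\{V\le t-\varrho\varepsilon^M\}$. The union of the closed $2\varrho$-balls is contractible in $\mathbb T^s$. So the Lusternik–Schnirelmann category in $\mathbb T^s$ satisfies
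$$\operatorname{cat}\{V\le t\}\le\operatorname{cat}\{V\le t-\varrho\varepsilon^M\}+1 .$$
The $s+1$ critical values $\inf\{t:\operatorname{cat}\{V\le t\}\ge i\}$, $1\le i\le s+1$, are therefore at least $\varrho\varepsilon^M$ apart.

Take corresponding critical points $\beta_1,\dots,\beta_{s+1}$, convergent along a sequence $\varepsilon_j\to0$. Apply Lemma 3 to this tuple, with $h_0=\prod_{i<i'}(V(\beta_i)-V(\beta_{i'}))$. ∎

## 5. Quasi-analyticity

Let $\omega\in\mathbb C^r$ satisfy
$$2\rho_k\le a_k(\omega),\qquad \rho_k=O\big((2^{-k}a_k(\omega))^\infty\big). \tag{5}$$
In particular $\omega$ is Bryuno. Let $\Phi$ and finitely many $x_\ell$ be complex $C^1$ functions on a punctured disc about $\eta=0$. Put
$$\mathcal B_n(\eta)=\sum_{k\le n}2^{-k}\sum_\ell\sum_{0<|\nu|\le2^k}\log^+\frac{\rho_k}{|x_\ell(\eta)-i\omega\cdot\nu|}.$$
We assume:

**(H1)** $x_\ell=c_\ell\eta^{p_\ell}+O(\eta^{p_\ell+1})$ with $c_\ell\ne0$ and integers $p_\ell\ge1$. The differential of the remainder is $O(\eta^{p_\ell})$.

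**(H2)** $\Phi=O(\eta^\infty)$. There are $C,c,\kappa>0$ and $m\ge0$ such that, for every $n$, $|\bar\partial\Phi|\le C|\eta|^{-m}e^{-\kappa2^n}$ wherever $\mathcal B_n\le c$.

**Proposition 5.** *Suppose also that $\{\nu\in\mathbb R^r:\omega\cdot\nu=0\}$ is a line. Then there is $X\subset(0,\infty)$, with $\operatorname{meas}(X\cap(0,\varrho))\le C_L\varrho^L$ for every $L\geq1$, such that $\Phi$ and all $\mathcal B_n$ vanish whenever $|\eta|\notin X$.*

*The $C_L$ depend only on the constants in (5) and (H1), and on the radius of a disc where the functions are defined and $|\Phi|\le|\eta|^2$.*

**Proof.** Write $\eta=e^{-\zeta}$, $\zeta=t+i\theta$. Gradients and integrals refer to the flat cylinder with coordinates $(t,\theta)$.

*Step 1: holes.* By (H1), $\log x_\ell=\log c_\ell-p_\ell\zeta+O(e^{-t})$ in $C^1$. So, on $\{t>t_*\}$ with $t_*$ large, it is the restriction of a locally bi-Lipschitz $p_\ell$-fold covering of the cylinder.

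For each $k$, $\ell$ and $0<|\nu|\le2^k$, consider the solutions $\zeta_j=t_j+i\theta_j$ of $x_\ell=i\omega\cdot\nu$ with $t_j>t_*$. Around each place a closed disc of radius $\sigma_j=C\rho_k/a_k$. Call it a *hole of level $k_j=k$*.

If $|x_\ell(\zeta)-i\omega\cdot\nu|<\rho_k$ and $t\ge2t_*$, then such a solution lies within $C|x_\ell(\zeta)-i\omega\cdot\nu|/a_k$ of $\zeta$. Hence
$$\mathcal B_n\le\sum_{k_j\le n}2^{-k_j}\log^+\frac{\sigma_j}{|\zeta-\zeta_j|}\qquad(t\ge2t_*). \tag{6}$$
There are $O(2^{rk})$ holes of level $k$, and $t_j\ge t$ implies $a_{k_j}\le Ce^{-t}$. By (5),
$$\sum_{t_j\ge t}\sigma_j\le C_Le^{-Lt}. \tag{7}$$
Increase $t_*$ so that the sum of all radii is less than $1$, and $|\Phi|\le e^{-2t}$ for $t>t_*$.

Call a circle $t=\text{const}$ or a ray $\theta=\text{const}$ *free* if it meets no hole. The free rays have angular measure greater than $1$. By (6) and (7), it suffices to prove that $\Phi=0$ on almost every free circle with $t>4t_*$. From now on constants may depend on all the data.

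*Step 2: counting.* A hole with $t_j\ge t$ has $|\omega\cdot\nu|\le C_1e^{-t}$. Let $q(t)$ be the least $|\nu|\ne0$ with $|\omega\cdot\nu|\le2C_1e^{-t}$.

The integer vectors with $|\omega\cdot\nu|\le C_1e^{-t}$ are $q(t)$-separated and lie within bounded distance of a line. So the number of holes of level $k$ with $t_j\ge t$ is at most $C2^k/q(t)$, and is zero if $2^k<q(t)$. The Bryuno condition gives
$$\int_0^\infty\frac{dt}{q(t)}\le\sum_{k\geq1}2^{1-k}\log^+\frac{2C_1}{a_k}<\infty .$$
Since $q$ is non-decreasing, the numbers $q_i=q(2^{i-1})$ satisfy
$$\sum_i2^i/q_i<\infty. \tag{8}$$

*Step 3: a cutoff of small energy.* Let $t_0\ge2t_*$ and $\Lambda\ge2$. Below, $o(1)$ denotes a finite quantity that is independent of $\Lambda$ and tends to $0$ as $t_0\to\infty$.

Call a hole *relevant* if $2^{k_j}\le A\Lambda t_j$, where $A$ is a large constant. Define the locally finite sum
$$\mathcal U=\sum_{\text{relevant}}2^{-k_j}\log^+\frac{\sigma_j}{|\zeta-\zeta_j|},$$
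and put $\Omega=\{t>t_0,\ \mathcal U<c\}$ and $\chi=(1-2\mathcal U/c)_+$. Apply (6) and (H2) with the largest $n$ such that $2^n\le A\Lambda(t-1)$. For $A$ large this gives
$$|\partial\Phi/\partial\bar\eta|\le|\eta|^{\Lambda+1}\quad\text{on }\Omega. \tag{9}$$

Let $\mathcal U_i$ be the part of $\mathcal U$ coming from holes that meet $\{2^i\le t\le2^{i+1}\}$. Their levels satisfy $q_i\le2^k\le4A\Lambda2^i$. By (8), only $O(\log\Lambda)$ levels occur. By Step 2, the sum of their weights $2^{-k_j}$ is at most $Cq_i^{-1}\log\Lambda$.

The positive part of $-\Delta\mathcal U_i$ has mass at most $2\pi$ times this sum. Therefore
$$\int|\nabla\min(\mathcal U_i,c/2)|^2=\int\min(\mathcal U_i,c/2)\,(-\Delta\mathcal U_i)\le Cq_i^{-1}\log\Lambda .$$
Summing with (8) gives the first of the following bounds. The second follows from (7).
$$\int_{t\ge2t_0}t|\nabla\chi|^2\le o(1)\log\Lambda,\qquad\int_{t\ge2t_0}|\nabla\chi|\le o(1). \tag{10}$$

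*Step 4: a superharmonic function.* Let $\Omega'=\Omega\cap\{|\Phi|>|\eta|^{\Lambda+1}\}$. Let $h$ be the Cauchy transform, in the $\eta$-plane, of $\mathbf 1_{\Omega'}\bar\partial\Phi/\Phi$. By (9), $h$ is continuous and $|h|\le2e^{-t_0}<1$. The function $e^{-h}\Phi$ is holomorphic on $\Omega'$. Put
$$u=\min\big(-\log|e^{-h}\Phi|,\ \Lambda t\big).$$
Near every point of $\Omega\setminus\Omega'$ we have $u=\Lambda t$. Thus $u$ is locally Lipschitz and superharmonic on $\Omega$, with $t\le u\le\Lambda t$. Since $\Phi=O(\eta^\infty)$, there is $T\ge\max(3t_0,\Lambda)$ such that $u=\Lambda t$ for $t\ge T$.

Let $\vartheta(t)$ be the continuous function that equals $1$ on $[3t_0,T]$, vanishes outside $[2t_0,2T]$, and is linear on the two remaining intervals. Then $\int t\vartheta'^2\le C$. The function $\phi=\vartheta\chi$ is Lipschitz with compact support in $\Omega$.

Put $w=\log(u/t)$. Superharmonicity gives
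$$0\le\int\nabla u\cdot\nabla\frac{t\phi^2}{u}=\int\Big(-\phi^2\partial_tw-t\phi^2|\nabla w|^2+2t\phi\nabla\phi\cdot\nabla w+\partial_t(\phi^2)\Big).$$
The last term integrates to zero. By Cauchy–Schwarz,
$$\int\phi^2\partial_tw+\frac12\int t\phi^2|\nabla w|^2\le2\int t|\nabla\phi|^2 .$$
Put $\xi=1-w/\log\Lambda$. Then $0\le\xi\le1$, and $\xi=0$ for $t\ge T$. Integrate the first term by parts, divide by $\log\Lambda$, and use (10):
$$\int_{2t_0\le t\le3t_0}\xi\chi^2(\vartheta^2)'+\frac{\log\Lambda}2\int t\phi^2|\nabla\xi|^2\le\frac C{\log\Lambda}+o(1). \tag{11}$$
Both terms on the left are non-negative.

*Step 5: the limit $\Lambda\to\infty$.* Outside the holes we have $\chi=1$, and $\xi$ converges pointwise to the indicator of $\{\Phi\ne0\}$.

First take $t_0=2t_*$. By (11), the integral of $|\nabla\xi|^2$ over the part outside the holes of any compact subset of $\{t>4t_*\}$ tends to $0$. By Fatou's lemma, the indicator is constant on almost every free circle and almost every free ray in this region. Every ray meets every circle, so all these constants agree.

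Suppose the common value is $1$. Then, for every $t_0$, the first term of (11) has lower limit at least $1$ as $\Lambda\to\infty$, as we see by integrating along the free rays. For large $t_0$ this contradicts (11). So the common value is $0$. ∎

## 6. From formal solutions to true ones

**Lemma 6.** *Let $\mathbb K$ be $\mathbb R$ or $\mathbb R((\eta))$. Let $\mathcal R$ be a ring of $\mathbb K$-analytic functions near $y^0\in\mathbb K^M$, closed under partial derivatives. After permuting coordinates, there are $g_1,\dots,g_k\in\mathcal R$ vanishing at $y^0$ such that:*

- *$\delta=\det\partial(g_1,\dots,g_k)/\partial(y_1,\dots,y_k)$ is non-zero at $y^0$;*
- *every element of $\mathcal R$ that vanishes at $y^0$ vanishes on the germ of the manifold $\{g_1=\dots=g_k=0\}$.*

**Proof.** Let $\mathfrak q$ be the ideal of elements vanishing at $y^0$. Choose $g_1,\dots,g_k\in\mathfrak q$ with independent differentials at $y^0$ and $k$ maximal. By maximality, the derivations
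$$h\mapsto\det\frac{\partial(g_1,\dots,g_k,h)}{\partial(y_1,\dots,y_k,y_j)},\qquad j>k,$$
preserve $\mathfrak q$. On the manifold, with coordinates $y_{k+1},\dots,y_M$, they act as $\delta\,\partial/\partial y_j$. By induction on the order, the restriction of any $h\in\mathfrak q$ has zero Taylor series. ∎

### An auxiliary system

Fix a real $\omega$ satisfying (5), a sign of $\varepsilon$, and a formal critical point $\hat\beta$. Substitute $\hat\beta$ into the Taylor series of the functions $J,N$ of §3, obtaining $\hat J,\hat N$. Since $(\omega,N_\omega)\in\mathcal G$, the error in (4) is $O(\varepsilon^\infty)$. Hence $(\hat\beta,\hat J,\hat N)$ solves $b=B=0$ formally.

Write $\varepsilon=\pm\eta^p$, with $p$ such that $\hat\beta$ and the eigenvalues of $\hat N$ are power series in $\eta$. Over the principal ideal domain $\mathbb C[[\eta]]$ we can write $\hat N=\hat K\hat T\hat K^{-1}$, with $\hat T$ upper triangular and $\hat K(0)$ invertible.

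Introduce a real vector $y$ of unknowns. It lists $\beta$, $J$, and the real and imaginary parts of:

- the entries of $K$;
- the entries of $T$ above the diagonal;
- one number $\lambda_j$ for each *distinct non-zero* diagonal entry of $\hat T$.

Thus diagonal entries of $T$ that are formally equal are kept equal, and those that are formally zero are kept zero. Our formal solution defines a real series $\hat y(\eta)$.

Extend $N(y)=KTK^{-1}$ holomorphically to complex $y$, and put $N^*(y)=\overline{N(\bar y)}$. Then
$$\Sigma(N(y))\cup\Sigma(N^*(y))=\{0\}\cup\{\ell(y)\}_\ell, \tag{12}$$
where $\ell$ runs over finitely many linear forms in the $\lambda$-coordinates. Each $\ell(\hat y)$ has a finite order $p_\ell\ge1$.

Let $\phi$ and $\phi^*$ be the components $(b,B)$ of $U^c$, evaluated with $N(y)$ and with $N^*(y)$ respectively. Set
$$F^c(\eta,y,\omega)=\big(\phi+\phi^*,\ i(\phi-\phi^*),\ i(N-N^*)\big).$$
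This map commutes with conjugation. By Proposition 1, it has an asymptotic expansion $\hat F$ at $(0,\hat y(0))$. This is a real formal series in $\eta$ and $y-\hat y(0)$, independent of $c$, and $\hat F(\eta,\hat y)=0$.

Apply Lemma 6 over $\mathbb R((\eta))$, at $\hat y$, to the ring generated over $\mathbb Z$ by the components of $\hat F$ and all their $y$-derivatives. Move along the resulting manifold by replacing the free coordinates $\hat y_j$, $j>k$, with long truncations. This gives a zero $\tilde y$ of $\hat F$ that agrees with $\hat y$ to any prescribed order.

Let $Y$ be the truncation of $\tilde y$ modulo $\eta^L$, with $L$ large. Complete $g_1,\dots,g_k$ to a square system $g$ by setting $g_j=y_j-Y_j(\eta)$ for $j>k$. Then $(Y,\omega)$ has the following property.

**(∗)** *The $\lambda$-coordinates of $Y(0)$ vanish. Each $\ell(Y)$ has order $p_\ell$, and $\det\partial_yg(\eta,Y)$ has order $m$. We have $g(\eta,Y)=O(\eta^L)$, where $L\ge2m+2+\max p_\ell$. The formal zero $\tilde y=Y+O(\eta^{L-m})$ of $g$ given by Hensel's lemma satisfies $\hat F(\eta,\tilde y)=0$.*

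The *type* of this system consists of its discrete data: the sign, $p$, the diagonal pattern of $T$, the order of the coordinates, the integer polynomials defining $g_1,\dots,g_k$, and $m,p_\ell,L$. There are countably many types. For a fixed type, (∗) also makes sense for complex $(Y,\omega)$ such that $a_k(\omega)\ge\rho_k$ for all $k$.

**Lemma 7.** *Let such a pair $(Y,\omega)$ satisfy (∗). For small $c>0$ there is a $C^1$ function $y(\eta)$ on a punctured disc, with asymptotic expansion $\tilde y$, such that*
$$x_\ell=\ell(y(\eta)),\qquad\Phi=F^c(\eta,y(\eta),\omega)$$
*satisfy (H1) and (H2). It is real when $Y,\omega,\eta$ are real. On compact families of one type, the disc and the constants are uniform, and $y$ depends continuously on $(Y,\omega)$.*

**Proof.** Realise $g$ as a function by using $F^c$ and its complex derivatives $\partial_y$. Take $c$ so small that Proposition 1(c) covers two more derivatives than occur in $g$. The matrices $N(Y(0))$ and $N^*(Y(0))$ are nilpotent. So $g$ and its first derivatives have the expected expansions at $(0,Y(0))$, and $\bar\partial g$ is flat there.

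The matrix $A=\partial_yg(\eta,Y(\eta))$ satisfies $\|A^{-1}\|\le C|\eta|^{-m}$. On the ball $|y-Y(\eta)|\le|\eta|^{m+1}$, the real differential of $g$ in $y$ is $A+O(\eta^{m+1})$. Hence $y\mapsto y-A^{-1}g$ is a contraction of this ball for small $\eta\ne0$.

Its fixed point $y(\eta)=Y+O(\eta^{L-m})$ is $C^1$ and has the stated reality, continuity and uniformity properties. Comparison with longer truncations of $\tilde y$ shows that $y$ has expansion $\tilde y$. Thus $\Phi=O(\eta^\infty)$.

Differentiate $g(\eta,y(\eta))=0$ and compare with $d[g(\eta,Y)]=O(\eta^{L-1})$. This gives $d(y-Y)=O(\eta^{L-2m-1})$, and (H1) follows.

If $\mathcal B_n\le c$, then by (12) both $(\omega,N(y))$ and $(\omega,N^*(y))$ lie in $\mathcal G_n(c)$. There $\bar\partial g$ and $\bar\partial F^c$ are $O(e^{-\kappa2^n})$. The identity
$$g_y\,y_{\bar\eta}+g_{\bar y}\,\overline{y_\eta}=0$$
gives $y_{\bar\eta}=O(|\eta|^{-m}e^{-\kappa2^n})$. The chain rule now gives (H2). ∎

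## 7. Proofs of Theorem A and Corollary B

For each sign of $\varepsilon$, Proposition 4 gives $s+1$ formal critical points, and one over each of the finitely many essential critical points. Apply §6 to each of them. Take the orders of approximation so high that distinct formal phases remain distinct.

Suppose that $\eta>0$ is small, $\Phi(\eta)=0$, and all $\mathcal B_n(\eta)=0$. Then $N$ is real, $b=B=0$, and $(\omega,N)\in\mathcal G$. Hence $U^c=U^0$ and $e=E=0$. We obtain a reducible $\omega$-torus with phase $\beta(\eta)$ and $z=O(\varepsilon)$. Averaging the equations of motion shows that $J=I_\omega+O(\varepsilon)$ and that the limiting phase is a critical point of $f_0$.

It remains to show that these conditions hold outside a subset of $(0,\varrho)$ of measure $O(\varrho^\infty)$. This estimate is preserved by the substitution $\varepsilon=\pm\eta^p$ and by finite unions.

### The case $r=2$

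Take $\rho_k=\min(1/2,2^{-k}a_k)^{w_k}$, where $1\le w_k\uparrow\infty$ so slowly that $\sum2^{-k}\log(1/\rho_k)<\infty$. This is possible because $\omega$ is Bryuno. Then (5) holds, and the real kernel of $\omega$ is a line. Lemma 7 and Proposition 5, applied to each component of $\Phi$, finish the proof. ∎

### The case $r=3$

The real kernel of $\omega$ is now a plane, but that of $\omega+ihe_1$ is a line for $h>0$. We continue (∗) to these complex frequencies and then let $h\to0$.

It suffices to treat almost every point of a small compact Diophantine set $\mathcal D$, with $|\omega\cdot\nu|\ge\gamma|\nu|^{-3}$ on $\mathcal D$. Take $\rho_k=\gamma'e^{-k^2}$ as in §3. Then (5) holds on $\mathcal D$.

*Step 1: countably many branches.* Fix a type. Regard $Y$ as a vector of coefficients, with the $\lambda$-coordinates of $Y(0)$ set to zero. The functions $\partial_\eta^i\partial_y^jF^0(0,Y(0),\omega)$ are smooth in the complex variables $(Y,\omega)$. By Proposition 1(b), they satisfy the Cauchy–Riemann equations wherever $a_k(\omega)\ge\rho_k$ for all $k$.

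Let $\mathcal R'$ be the countable $\mathbb Q$-algebra generated by these functions and the coordinates of $Y$. The coefficients produced by Hensel's lemma are elements of $\mathcal R'$ divided by powers of the leading coefficient of $\det\partial_yg(\eta,Y)$. So (∗) consists of open conditions together with the vanishing of a fixed family of elements of $\mathcal R'$.

For fixed $\omega\in\mathcal D$, all elements of $\mathcal R'$ are real-analytic in $Y$ on a common domain. Apply Lemma 6 over $\mathbb R$, and give the free coordinates nearby rational values. This moves $Y$ arbitrarily little, preserves (∗), and makes $Y$ a non-degenerate zero of a square system of elements of $\mathcal R'$.

Distinct formal phases remain distinct under a small enough move. A limiting phase that was an isolated critical point of $f_0$ will be unchanged, because the limiting phase of the resulting tori is critical.

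By the implicit function theorem, the real non-degenerate zeros of all these systems lie on the graphs of countably many smooth maps $\omega\mapsto Y(\omega)$, defined on open subsets of $\mathbb C^3$. For each graph, let $Z$ be the set of $\omega\in\mathcal D$ at which $(Y(\omega),\omega)$ satisfies (∗). By Fubini's theorem, for almost every $\omega\in Z$ the set
$$Z_\omega=\{x\in\mathbb R:\omega+xe_1\in Z\}$$
has positive measure in every neighbourhood of $0$. Discard the exceptional null sets of all the graphs.

*Step 2: continuation.* Fix a remaining $\omega$ and one of its branches. For small $h_0$, consider the Lipschitz Jordan domain
$$\mathcal W=\{x+ih:\ |x|<h_0/2,\ \operatorname{dist}(x,Z_\omega)<h<h_0\}.$$
If $x'\in Z_\omega$ and $|x-x'|<h$, then
$$|(\omega+(x+ih)e_1)\cdot\nu|\ge|(\omega+x'e_1)\cdot\nu|/\sqrt2 .$$
So $a_k\ge\rho_k$ throughout $\omega+\mathcal We_1$. Hence $Y$, and all elements of $\mathcal R'$ evaluated on its graph, are holomorphic on $\mathcal W$ and continuous on its closure.

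The elements required to vanish in (∗) do so on a boundary set of positive length. By the Riesz–Privalov uniqueness theorem for Jordan domains with rectifiable boundary, they vanish identically. Thus (∗) holds at $\omega_h=\omega+ihe_1$ for $0\le h\le h_0/2$.

*Step 3: the limit.* Lemma 7 gives functions $\Phi_h$ on a common disc, continuous in $h$. Since $a_k(\omega_h)\ge a_k(\omega)$, condition (5) holds uniformly. For $h>0$, Proposition 5 gives
$$\operatorname{meas}\{\eta\in(0,\varrho):\Phi_h(\eta)\ne0\}\le C_L\varrho^L,$$
with $C_L$ independent of $h$. By Fatou's lemma the same bound holds at $h=0$.

Finally, (6) and (7) do not use the hypothesis on the kernel. At $h=0$ they give the same bound for the set where some $\mathcal B_n\ne0$. This proves Theorem A. ∎

### Proof of Corollary B

Fix $\delta>0$. Call $(\omega,\varepsilon)$ *good* if there are $s+1$ $\omega$-tori with distinct phases for which the angular part of $z$ is bounded by $\delta$ on $|\operatorname{Im}\psi|<\kappa$. By Montel's theorem the good set is $\sigma$-compact, hence measurable.

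In Gentile's model, rescaling time shows that $(\mu\omega,\varepsilon)$ is good exactly when $(\omega,\varepsilon/\mu^2)$ is. By Theorem A, for almost every unit vector $\omega$ and every $R>1$, the measure of
$$\{\mu\in[1/R,R]:(\mu\omega,\varepsilon)\text{ is not good}\}$$
tends to $0$ with $\varepsilon$. Polar coordinates and dominated convergence finish the proof. ∎
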